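\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[A Limit Theorem for Lipschitz Random Surfaces]{A Limit Theorem for Height Fluctuations of Lipschitz Random Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For random surfaces with convex potentials and bounded increments, we show that the Laplace transform of the height has no zeros in a strip whose width does not depend on the domain or on the boundary condition. The normalized height is therefore asymptotically Gaussian whenever its variance diverges. This proves the one-point central limit theorem in every rough phase of the integer-valued nearest-neighbor models on $\Z^2$, at any slope, and at almost every non-frozen position of a uniformly random alternating sign matrix.
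\end{abstract}
\maketitle

\section{Introduction}

A {\it random surface} is a random function on the vertices of a graph, whose probability is a product of weights attached to its increments along the edges. We consider log-concave weights of bounded support, so that the surface is {\it Lipschitz}. This class contains uniformly chosen Lipschitz functions and the height functions of lozenge tilings, of square ice, and of the six-vertex model with $c\geq\max(a,b)$. The general theory is developed in Sheffield's monograph \cite{Sh}.

In two dimensions such a surface is often rough, meaning that its fluctuations grow with the distance to the boundary. It has long been expected that they are then Gaussian, whatever the potential and the slope; see the open problems in \cite[Chapter 10]{Sh}. The strong form of this prediction is convergence to the Gaussian free field. Our subject is its one-point form, that the height at a vertex, centered and divided by its standard deviation, is asymptotically normal.

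Gaussian limits for dimer models were derived from their determinantal structure, beginning with Kenyon \cite{Ke}. For real heights with smooth and uniformly convex potentials they are known through homogenization, see Miller \cite{Mi}, but that method does not accept discrete heights or hard constraints. Giuliani, Mastropietro and Toninelli \cite{GMT} treated small perturbations of dimer models on the torus, including tilted ones, by renormalization.

Away from the determinantal point, progress has centered on zero slope. Roughness of flat surfaces was established for square ice \cite{DHLRR}, for the six-vertex model \cite{DKMO,GL}, and for Lipschitz functions on the triangular lattice \cite{GM}. Wu \cite{Wu} used crossing estimates to prove a central limit theorem for flat square ice. Recently Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} obtained the free field limit of the zero-slope six-vertex model for $a=b=1$ and $\sqrt3\leq c\leq2$. These arguments rely on the symmetries of the flat phase. To our knowledge no central limit theorem was known for square ice at a non-zero slope, or in the bulk under domain wall boundary conditions, where it is the model of a uniformly random alternating sign matrix.

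A route that needs no symmetry was found for a different system, the symmetric exclusion process. There the stability theory of Borcea, Br\"and\'en and Liggett \cite{BBL} forces the generating function of the particle current to have only real zeros. Liggett \cite{Li} and Vandenberg-Rodes \cite{VR} deduced that the current is Gaussian as soon as its variance diverges, and in \cite{VR} this is done for general rates and initial states.

A height is also a current: it counts the level lines that pass between a vertex and the boundary. In this paper we follow the plan of \cite{VR} and locate the zeros of its generating function. This settles the one-point problem for Lipschitz surfaces with convex potentials. We do not identify the constant in the growth of the variance, and we do not prove convergence to the free field.

\section{Height fluctuations}

Let $G=(V,E)$ be a connected, locally finite simple graph. We assume that for some integer $\ell\geq3$,
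\begin{equation}\label{cycles}
\text{every cycle of $G$ is a finite sum, modulo 2, of cycles of length at most $\ell$.}
\end{equation}
One can take $\ell=4$ for $\Z^2$, and $\ell=3$ for the triangular lattice or for $\Z^2$ with both diagonals added. A {\it domain} is a finite set $U\subset V$ whose complement is non-empty and connected. Write $E_U$ for the set of edges with an endpoint in $U$.

Give each edge $e=uv$ an orientation, and put $\nabla_eh=h(v)-h(u)$. Fix an integer $m\geq1$, and let $\Phi_e:\R\to(-\infty,\infty]$ be convex functions, each of which is infinite outside some interval of length $m$. They need not be symmetric, and they may vary from edge to edge. The surface in $U$ with boundary condition $\xi$ is the random function $h$, equal to $\xi$ off $U$, with density proportional to
\begin{equation}\label{model}
\prod_{e\in E_U}\exp\big(-\Phi_e(\nabla_eh)\big).
\end{equation}
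The reference measure is counting measure on $\Z^U$, with $\xi$ integer valued, or else Lebesgue measure on $\R^U$. We always assume that the total mass is positive.

For a random variable $X$ of positive variance, set
\[d(X)=\sup_{t\in\R}\bigg|P\bigg(\frac{X-\E X}{\sqrt{\Var X}}\leq t\bigg)-P(\mathcal N\leq t)\bigg|,\]
where $\mathcal N$ is standard normal. The main result is the following.

\begin{theorem}\label{main}
Let $h$ be the surface (\ref{model}) in any domain, with any boundary condition. Let $X=\sum_{x\in U}\alpha_xh(x)$, where $\sum|\alpha_x|\leq1$, and suppose $\Var X>0$. Then, for a universal constant $C$,
\begin{equation}\label{BE}
d(X)\leq C\,m\ell\,(\Var X)^{-\frac12}.
\end{equation}
Moreover the cumulants of $X$ satisfy $|\kappa_n|\leq n!\,(m\ell)^{n-2}\Var X$ for all $n\geq2$.
\end{theorem}

An integer-valued variable of variance $\sigma^2$ has an atom of size at least a constant times $(1+\sigma)^{-1}$, by Chebyshev's inequality. So for integer heights the order in (\ref{BE}) is optimal, and $h(x)$ is asymptotically normal {\it if and only if} its variance diverges. By the Cram\'er--Wold device, the centered heights at finitely many vertices are jointly asymptotically normal whenever their covariance matrix converges after division by a diverging factor.

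Consider next integer heights on $\Z^2$, with one potential for horizontal edges and one for vertical edges. Let these be finite exactly on closed intervals $I_1,I_2$ with integer endpoints. A {\it Gibbs measure} is a law on height functions whose conditional distribution in each box is (\ref{model}). A {\it gradient} Gibbs measure is the same thing for height functions modulo constants. The latter is {\it rough} if it is not the image of any Gibbs measure. We use the following result of Sheffield \cite[Chapters 6, 8 and 9, in particular Theorem 9.1.1]{Sh}.

\begin{enumerate}
\item[(S)] For each $u$ in the interior of $I_1\times I_2$ there is exactly one ergodic gradient Gibbs measure $\nu_u$ of slope $u$. It is extremal among gradient Gibbs measures, and it is rough if $u\notin\Z^2$.
\end{enumerate}

\begin{theorem}\label{phases}
If $\nu_u$ is rough, and in particular if $u\notin\Z^2$, then under $\nu_u$
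\[\frac{h(x)-h(0)-u\cdot x}{\sqrt{\Var(h(x)-h(0))}}\Rightarrow\mathcal N\quad\mbox{ as }|x|\to\infty.\]
\end{theorem}

Our principal example is the {\it six-vertex model}. Its configurations are the functions $H:\Z^2\to\Z$ with $H(v)\equiv v_1+v_2$ modulo 2 and $|H(u)-H(v)|=1$ for neighbors. A unit square has weight $a>0$ if $H$ differs at the ends of its diagonal of direction $(1,1)$, and weight $b>0$ if $H$ differs at the ends of the other diagonal. Otherwise it is {\it of type $c$}, and has weight $c>0$. Put
\[h(v)=\tfrac12\big(H(v)-v_1-v_2\big).\]
The increments of $h$ in the two coordinate directions lie in $\{-1,0\}$. Its increment along a diagonal takes three consecutive values, with weights $(a/c,1,a/c)$ or $(b/c,1,b/c)$. Hence for $c\geq\max(a,b)$ the model has the form (\ref{model}) on $\Z^2$ with diagonals, with $m=2$ and $\ell=3$. {\it Square ice} is the case $a=b=c$, in which the diagonals can be dropped.

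An {\it alternating sign matrix} $A$ has entries in $\{0,\pm1\}$, and the non-zero entries of each row and column alternate in sign and add up to 1. Let
\[s(i,j)=\sum_{i'\leq i,\ j'\leq j}A_{i'j'}\]
be its corner sums. Setting $h=-s$ identifies the $n\times n$ matrices with the square ice configurations in $U=\{1,\dots,n-1\}^2$ with boundary condition $H(i,j)=|i-j|$ \cite{EKLP}. Non-zero entries correspond to squares of type $c$. Near the corners of a large matrix the entries are zero with high probability, and such frozen positions must be excluded from any limit theorem.

\begin{theorem}\label{asm}
Let $A$ be a uniformly random $n\times n$ alternating sign matrix.
\begin{enumerate}
\item Each $s(i,j)$ is distributed as a sum of independent Bernoulli variables.
\item Fix $\varepsilon>0$. Among the positions with $P(A_{ij}\neq0)\geq\varepsilon$, all but $o(n^2)$ satisfy $d(s(i,j))\leq\varepsilon$. If $\varepsilon$ is small enough, there are at least $\varepsilon n^2$ such positions for all large $n$.
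\end{enumerate}
\end{theorem}

Theorems \ref{phases} and \ref{asm} are completed in the last section, which also contains further examples.

\section{Zeros and random surfaces}

If the generating polynomial of a random count has only real zeros, then it factors into linear terms, and the count is a sum of independent Bernoulli variables. Its third cumulant is then bounded by its variance, which is the source of the normal approximation in \cite{Li,VR}. For part of the six-vertex phase diagram the same structure is present.

\begin{prop}\label{bern}
Suppose $\max(a,b)\leq c\leq\sqrt{a^2+b^2}$. Consider the six-vertex model in any domain $U$ of the nearest-neighbor lattice $\Z^2$, with boundary condition given by any configuration. For $x\in U$, the height $h(x)$ is distributed as a constant plus a sum of independent Bernoulli variables.
\end{prop}

We prove this in Section 4. It cannot extend to all surfaces, since a single increment may be uniform on $\{0,1,2\}$. However, Michelen and Sahasrabudhe \cite{MS} showed that a zero-free sector around the positive axis is enough for a normal approximation, and Eremenko and Fryntov \cite{EF} gave a version for real variables. For the Laplace transform the sector becomes a strip, and this weaker property does hold in general. Set
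\[k=m\ell,\qquad\delta=\frac{\pi}{2k}.\]

\begin{prop}\label{strip}
Let $X$ be as in Theorem \ref{main}, and let $M(\zeta)=\E e^{\zeta X}$. For every real $\lambda$, the function $\theta\mapsto|M(\lambda+i\theta)|$ is strictly positive and non-increasing on $[0,\delta)$.
\end{prop}

Monotonicity in $\theta$ is also the mechanism in \cite{EF}. As we obtain it directly, the deduction of the theorem is short.

\begin{proof}[Proof of Theorem \ref{main}]
The variable $X$ is bounded, so $M$ is entire. By Proposition \ref{strip} and conjugation, $M$ has no zeros in the strip $|\im\zeta|<\delta$. Let $L=\log M$ be the branch that is real on the real axis. For $0\leq\theta<\delta$,
\[\im L'(\lambda+i\theta)=-\frac{\partial}{\partial\theta}\log|M(\lambda+i\theta)|\geq0.\]
Write $L'(\zeta)=\sum_{n\geq0}\beta_n\zeta^n$, where $\beta_n=\kappa_{n+1}/n!$ is real and $\beta_1=\sigma^2:=\Var X$. For $n\geq1$ and $r<\delta$ we have
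\[\beta_nr^n=\frac2\pi\int_0^\pi\im L'(re^{it})\sin nt\,dt.\]
Since $|\sin nt|\leq n\sin t$ on $[0,\pi]$, it follows that $|\beta_n|r^n\leq n\beta_1r$. (This is the classical coefficient bound for typically real functions.) Letting $r\to\delta$ gives
\begin{equation}\label{cumulants}
|\kappa_n|\leq n!\,\delta^{2-n}\sigma^2,\qquad n\geq2,
\end{equation}
and $\delta^{-1}\leq m\ell$.

Let $\varphi$ be the characteristic function of $(X-\E X)/\sigma$. For $|t|\leq\delta\sigma/5$, (\ref{cumulants}) shows that $\varphi(t)=\exp(-t^2/2+R(t))$ with
\[|R(t)|\leq t^2\sum_{j\geq1}\Big(\frac{|t|}{\delta\sigma}\Big)^j\leq\frac{5|t|^3}{4\delta\sigma}\leq\frac{t^2}4.\]
Thus $|\varphi(t)-e^{-t^2/2}|\leq\frac54(\delta\sigma)^{-1}|t|^3e^{-t^2/4}$ in this range. Esseen's smoothing inequality \cite[Chapter V]{Pe} states that
\[d(X)\leq C\int_{-T}^T\frac{|\varphi(t)-e^{-t^2/2}|}{|t|}\,dt+\frac CT,\]
and the choice $T=\delta\sigma/5$ gives (\ref{BE}).
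\end{proof}

To prove Proposition \ref{strip} we take two independent copies of the surface and fix their sum, as in Sheffield's cluster swapping \cite{Sh}. This removes both the boundary condition and the real part of $\zeta$, and leaves a symmetric surface. The next lemma treats that surface. Its proof uses the cluster reflections of Cohen-Alloro and Peled \cite{CP}, and Tim\'ar's argument for the connectivity of boundaries \cite{Ti}.

\begin{lemma}\label{sym}
Let $U$ be a domain, and let $r_e\in[0,m]$ for $e\in E_U$. For $v\in U$ let $\Gamma_v$ be one of $2\Z$ and $2\Z+1$, with counting measure, or else let every $\Gamma_v$ be $\R$, with Lebesgue measure. Define
\[\mathcal P=\big\{D:\ D=0\mbox{ off }U,\ \ D(v)\in\Gamma_v\mbox{ for }v\in U,\ \ |\nabla_eD|\leq r_e\mbox{ for }e\in E_U\big\},\]
and, for $\sum|\alpha_v|\leq1$,
\[\Psi(\theta)=\int_{\mathcal P}\exp\Big(i\theta\sum_{v\in U}\alpha_vD(v)\Big)dD.\]
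Then $\Psi$ is real, non-negative and non-increasing on $[0,\delta)$. If $\Psi(0)>0$, it is strictly positive there.
\end{lemma}

\begin{proof}
The symmetry $D\mapsto-D$ shows that $\Psi$ is real. We use induction on $|U|$; for the empty domain $\Psi=1$.

Given $D\in\mathcal P$, call an edge $e=uv$ of $E_U$ {\it blocked} if, for some sign $\epsilon$,
\begin{equation}\label{blocked}
|D(u)-\epsilon k|+|D(v)-\epsilon k|\leq r_e.
\end{equation}
Both endpoint values are then within $m$ of $\epsilon k$. Since $k>m$, the sign $\epsilon$ is that of $D(u)$, and we call it the sign of the edge. An edge with an endpoint off $U$ is never blocked.

Let $K(D)$ consist of $V\setminus U$ and of all vertices joined to it by a path of unblocked edges. This set is connected, and it contains the neighbors of $V\setminus U$. So its complement is a proper subset of $U$. If $|D(u)|<k\leq|D(v)|$, then (\ref{blocked}) holds with $\epsilon$ the sign of $D(v)$, because its left side equals $|\nabla_eD|$. Therefore
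\begin{equation}\label{small}
|D|<k\quad\mbox{ on }K(D).
\end{equation}

Let $C$ be a connected component of $V\setminus K(D)$. Every other component is adjacent to $K(D)$, so $V\setminus C$ is connected and $C$ is a domain. All edges leaving $C$ end in $K(D)$ and are blocked. We claim that they have the same sign.

Suppose that one of them is positive and another is negative. Since $C$ and $V\setminus C$ are connected, some cycle crosses the boundary of $C$ at exactly these two edges. It contains an odd number of positive boundary edges. By (\ref{cycles}), so does some cycle of length at most $\ell$. This short cycle crosses the boundary of $C$ an even number of times, so it also contains a negative boundary edge. Along it, $D$ passes from a value at least $k-m$ to a value at most $-(k-m)$ in at most $\ell/2$ steps. Hence $2(k-m)\leq m\ell/2$, which is false. This proves the claim, and we write $\epsilon_C$ for the common sign.

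Now fix a pair $(K,g)$ that occurs as $(K(D),D|_{K(D)})$. The signs $\epsilon_C$ are determined by $g$. An extension $D$ of $g$, with $D(v)\in\Gamma_v$, lies in $\mathcal P$ and has $K(D)=K$ exactly when the following hold for each component $C$ of $V\setminus K$:
\begin{align*}
|\nabla_eD|&\leq r_e&&\mbox{for edges $e$ inside $C$,}\\
|D(v)-\epsilon_Ck|&\leq r_e-|g(u)-\epsilon_Ck|&&\mbox{for }e=uv\mbox{ with }u\in K,\ v\in C.
\end{align*}
Indeed, the second line says that $e$ is blocked, and it implies $|\nabla_eD|\leq r_e$. Its right side lies in $[0,m]$.

These conditions involve each component separately. They say that $D-\epsilon_Ck$ on $C$, extended by zero, ranges over a set of the same kind as $\mathcal P$, for the domain $C$ and the sets $\Gamma_v-\epsilon_Ck$. Let $\Psi_C$ be the corresponding function, formed with the coefficients $(\alpha_v)_{v\in C}$. The integral over the extensions of $g$ is then $e^{i\theta Y}\prod_C\Psi_C(\theta)$, where
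\[Y=\sum_{v\in K\cap U}\alpha_vg(v)+k\sum_C\epsilon_C\sum_{v\in C}\alpha_v.\]
By (\ref{small}), $|Y|\leq k$. As $\Psi$ and the $\Psi_C$ are real, Fubini's theorem gives
\[\Psi(\theta)=\sum_K\int\cos(\theta Y)\prod_C\Psi_C(\theta)\,dg,\]
where the sum and integral run over the pairs $(K,g)$ that occur. On $[0,\delta)$ the cosine is positive and non-increasing, and the induction hypothesis applies to each $\Psi_C$. So the integrand is non-negative and non-increasing, and it stays positive if it is positive at $\theta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strip}]
Let $h'$ be an independent copy of $h$, and put $S=h+h'$ and $D=h-h'$. Then
\begin{equation}\label{two}
|M(\lambda+i\theta)|^2=\E\exp\Big(\lambda\sum_v\alpha_vS(v)+i\theta\sum_v\alpha_vD(v)\Big).
\end{equation}
We change variables from $(h,h')$ to $(S,D)$, and fix $S$. The function $D$ vanishes off $U$. On $U$ it ranges over $D(v)\in S(v)+2\Z$ in the integer case, and over $\R$ in the real case. Its weight is $\prod_{e\in E_U}w_e(\nabla_eD)$, where
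\[w_e(t)=\exp\Big(-\Phi_e\Big(\frac{\nabla_eS+t}2\Big)-\Phi_e\Big(\frac{\nabla_eS-t}2\Big)\Big).\]
The function $w_e$ is bounded, even and log-concave, and so is non-increasing in $|t|$. It vanishes for $|t|>m$, since the two arguments of $\Phi_e$ differ by $t$. Consequently there is a finite measure $\rho_e$ on $[0,m]$ with
\[w_e(t)=\int1_{\{|t|\leq r\}}\,\rho_e(dr)\]
for all integers $t$ in the integer case, and for almost every $t$ in the real case.

For fixed $S$, the integral over $D$ in (\ref{two}) is therefore a mixture of functions $\Psi$ from Lemma \ref{sym}. The remaining factor $\exp(\lambda\sum\alpha_vS(v))$ is positive and does not depend on $D$ or $\theta$. So (\ref{two}) is itself a mixture of such functions. It is positive at $\theta=0$, and the lemma gives the result.
\end{proof}

\section{Sums of Bernoulli variables in the six-vertex model}

Here we prove Proposition \ref{bern}. We begin at the free-fermion point $c^2=a^2+b^2$, where the model is a dimer model, and then change the weights one square at a time.

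Let $\mathcal G$ be a finite bipartite graph drawn on the sphere, with edges oriented from white to black and with non-zero weights $w_e=|w_e|e^{i\phi_e}$, where $\phi_e\in\R$. The {\it flux} $\phi_f$ through a face $f$ is the sum of $\phi_e$ over the edges having $f$ on their left, minus the sum over those having $f$ on their right. Deleting edges or vertices merges faces and adds their fluxes, so it cannot increase $\sum_f|\phi_f|$. Let $Z(\mathcal G)$ be the total weight of the perfect matchings.

The first lemma belongs to the circle of ideas behind the Harnack property of dimer spectral curves \cite{KOS}, and the angles in its proof are those of the embeddings in \cite{KLRR}.

\begin{lemma}\label{dimer}
If $\mathcal G$ has a perfect matching and $\sum_f|\phi_f|<2\pi$, then $Z(\mathcal G)\neq0$.
\end{lemma}

\begin{proof}
Take a counterexample with the fewest edges. It is connected, since $Z$ factors over components, and every edge lies in a perfect matching, since other edges could be deleted. For $e=uv$ let $J_e=w_eZ(\mathcal G-u-v)$ be the weight of the matchings containing $e$. By minimality $J_e\neq0$, while at every vertex $v$,
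\begin{equation}\label{kirchhoff}
\sum_{e\ni v}J_e=Z(\mathcal G)=0.
\end{equation}
In particular all degrees are at least 2. There is no cut vertex, as such a vertex would be matched into the same odd component in every perfect matching. Hence every face is bounded by a cycle.

By Kasteleyn's theorem \cite{Ka} there are signs $s_e$, with product $(-1)^{j+1}$ around each face of length $2j$, such that the white-by-black matrix with entries $s_ew_e$ has determinant $\pm Z(\mathcal G)$, identically in the weights. The determinant vanishes, so the matrix of cofactors has rank at most one. Thus $J_e=s_ew_e\,p(u)q(v)$ for $e=uv$ and some functions $p,q$. Around a face $f$ with consecutive edges $e_1,\dots,e_{2j}$ the factors $p$ and $q$ cancel, and
\begin{equation}\label{face}
\arg\prod_{i=1}^j\Big(-\frac{J_{e_{2i-1}}}{J_{e_{2i}}}\Big)\equiv\pi\pm\phi_f\pmod{2\pi}.
\end{equation}

To each corner of a face, between edges $e$ and $e'$, assign the angle $\gamma\in[0,\pi]$ between $J_e$ and $-J_{e'}$. By (\ref{face}), the angles at $j$ alternate corners of $f$ add up to at least $\pi-|\phi_f|$. The same is true of the other $j$ corners. If $\mathcal G$ has $n_0$ vertices, $n_1$ edges and $n_2$ faces, then
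\[\sum\gamma\geq2\pi n_2-2\sum_f|\phi_f|>2\pi(n_2-2).\]
On the other hand, by (\ref{kirchhoff}) the numbers $J_e$ at a vertex do not lie in an open half-plane. A closed tour of their directions therefore has length at least $2\pi$, which says that $\sum(\pi-\gamma)\geq2\pi$ over the corners at that vertex. There are $2n_1$ corners in all, so $\sum\gamma\leq2\pi(n_1-n_0)$. This contradicts Euler's formula $n_1-n_0=n_2-2$.
\end{proof}

For $w=(a_1,a_2,b_1,b_2,c_1,c_2)$, put $F(w)=c_1c_2-a_1a_2-b_1b_2$. We call $w$ positive if all six entries are.

\begin{lemma}\label{transfer}
Let $Z:\R^6\to\C$ be linear, with $Z(w)\neq0$ for every positive $w$ such that $F(w)=0$. Then $Z(w)\neq0$ for every positive $w$ such that
\begin{equation}\label{region}
\max(a_1a_2,b_1b_2)<c_1c_2\leq a_1a_2+b_1b_2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $Z(w)=0$ for such a $w$. It is enough to find $w'$ with non-negative entries, $Z(w')=0$ and $F(w')>0$. For $F(w)\leq0$, so the half-open segment $[w,w')$ then contains a positive vector at which $F$ and $Z$ both vanish.

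Let $A_1,A_2,B_1,B_2\in\C$ be the first four of the six terms of $Z(w)$, and let $T$ be their sum. Suppose first that $T=sA_i+tB_j$ for some $i,j$ and some $s,t\geq0$. Multiply $a_i$ by $s$ and $b_j$ by $t$, and set the other $a$ and the other $b$ to zero. The resulting $w'$ has $Z(w')=0$ and $F(w')=c_1c_2>0$.

Assume now that there is no such representation. By Carath\'eodory's theorem $T$ is a non-negative combination of two of the four numbers. Exchanging the roles of $a$ and $b$ if necessary, $T=s_1A_1+s_2A_2$. Here $s_1,s_2>0$ and $A_1,A_2$ are linearly independent over $\R$, since otherwise $T$ would be a non-negative multiple of one of them.

Write $B_j=p_jA_1+q_jA_2$. If $p_j>0$ or $q_j>0$, the ray $T-tB_j$, $t\geq0$, leaves the cone spanned by $A_1$ and $A_2$. At the exit point it is a non-negative multiple of some $A_i$, which we have excluded. So $p_j,q_j\leq0$, and
\[s_1=1+p_1+p_2\leq1,\qquad s_2=1+q_1+q_2\leq1.\]
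Then $w'=(s_1a_1,s_2a_2,0,0,c_1,c_2)$ has $Z(w')=0$ and $F(w')\geq c_1c_2-a_1a_2>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bern}]
Call an edge of $\Z^2$ {\it marked} if $H$ is smaller at its odd endpoint than at its even endpoint. The marked sides of a unit square form one of six patterns: no side, all four sides, or the two sides at one corner. The first two have type $c$, and we give them weights $c_1,c_2$. The patterns at the two corners on the $(1,1)$ diagonal get weights $a_1,a_2$, and the remaining two get $b_1,b_2$. We allow these six weights to differ between the squares that meet $U$. Since the complement of $U$ is connected, configurations correspond bijectively to markings of $E_U$ which, together with the prescribed marks on the other edges, give an allowed pattern in every square.

Fix $z=|z|e^{i\theta}$ with $z\neq0$ and $|\theta|<\pi$. Let $Z(z)$ be the sum over configurations of their weight times $z^{h(x)}$. We first show that $Z(z)\neq0$ when $F=0$ in every square, using the standard correspondence with dimers.

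Place a 4-cycle inside each square, with one node next to each side. Join the two nodes next to a common side by a {\it leg} crossing that side. The result is the bipartite square-octagon graph, in which each octagon contains one vertex of $\Z^2$. Let the legs used by a matching be the marked edges. The marks in a square can be completed to a matching of its four nodes exactly when they form an allowed pattern. Give each edge of the 4-cycle the weight of the corner pattern that it completes, divided by $c_2$. The fully marked pattern then has weight 1, and the empty pattern has weight $(a_1a_2+b_1b_2)/c_2^2=c_1/c_2$. So all six weights are reproduced, up to the factor $c_2$.

Keep only the squares meeting $U$. Delete each leg whose mark is prescribed, together with its endpoints if it is marked. The perfect matchings of the remaining graph represent our configurations.

Choose a self-avoiding path in $E_U$ from $x$ to the complement of $U$. Up to an additive constant, $h(x)$ is the number of marked edges that the path traverses from an even vertex to an odd one, minus the number traversed the other way. Give the corresponding legs the weights $z$ and $z^{-1}$, with arguments $\pm\theta$. The four legs of an octagon all have that octagon on the same side. So before the deletions the flux is $\pm\theta$ in the octagons at the two ends of the path, and zero in all other faces. By Lemma \ref{dimer}, $Z(z)\neq0$.

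Now $Z(z)$ is linear in the six weights of each square. Applying Lemma \ref{transfer} to the squares in turn, we find that $Z(z)\neq0$ whenever (\ref{region}) holds in every square. This covers $\max(a,b)<c\leq\sqrt{a^2+b^2}$. The case $c=\max(a,b)$ follows from Hurwitz's theorem on $\C\setminus(-\infty,0]$, because $Z(1)>0$.

The Laurent polynomial $\E z^{h(x)}$ thus has all its zeros in $(-\infty,0]$. It is a power of $z$ times a product of factors $1-p+pz$ with $0<p<1$, as required.
\end{proof}

The first part of Theorem \ref{asm} is the case $a=b=c$, since $s(i,j)=-h(i,j)$ is non-negative.

\section{Examples}

It remains to check that the variance diverges. Consider integer heights on $\Z^2$, possibly with diagonals, and translation invariant potentials. Let $\Lambda_R=\{-R,\dots,R\}^2$. Write $v_R(\xi)$ for the variance of the height at $0$ of the surface in $\Lambda_R$ with boundary condition $\xi$. This is a bounded function of finitely many increments of $\xi$. For a surface in a domain containing $x+\Lambda_R$, conditioning on the heights outside that box gives
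\begin{equation}\label{total}
\Var h(x)\geq\E\,v_R\big(h(x+\cdot)\big).
\end{equation}
The following is a standard reformulation of roughness; compare \cite[Chapter 8]{Sh}.

\begin{lemma}\label{rough}
If $\nu$ is an extremal and rough gradient Gibbs measure, then $v_R\to\infty$ in $\nu$-probability.
\end{lemma}

\begin{proof}
Otherwise there are $B<\infty$ and $\varepsilon\in(0,1)$ with $\nu(v_R\leq B)\geq\varepsilon$ for infinitely many $R$. For such $R$, condition $\nu$ on this event. Fix the additive constant in $h$ so that the surface in $\Lambda_R$ with boundary condition $h$ has its mean at $0$ in $[0,1)$. Both operations depend only on the increments outside $\Lambda_R$. So we obtain a law on height functions that has the Gibbs property inside $\Lambda_R$, and for which $\E h(0)^2\leq B+1$.

The increments are bounded, so these laws are tight, and any subsequential limit is a Gibbs measure. Its image $\nu'$ is a gradient Gibbs measure with $\varepsilon\nu'\leq\nu$. By extremality $\nu'=\nu$, contradicting roughness.
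\end{proof}

1. {\it Rough phases.} We prove Theorem \ref{phases}. By (S) the measure $\nu_u$ is extremal. By backward martingale convergence it is therefore the limit of the surfaces in $\Lambda_R$, taken with a $\nu_u$-typical boundary condition. For fixed $x$, the variable $X=\frac12(h(x)-h(0))$ takes values in a fixed finite set, so (\ref{BE}) passes to the limit and holds under $\nu_u$. For $x\notin\Lambda_R$, conditioning on the increments outside $\Lambda_R$ gives $\Var(h(x)-h(0))\geq\E v_R$. By Lemma \ref{rough} the variance tends to infinity with $|x|$, which proves the theorem.

For square ice, $I_1\times I_2=[-1,0]^2$ has no integer point in its interior. The theorem thus holds at every interior slope.

\smallskip
2. {\it Alternating sign matrices.} We prove the second part of Theorem \ref{asm}. Let $\mathcal C_x$ be the event that the unit square with upper right corner $x$ has type $c$. Fix $\varepsilon>0$ and $B<\infty$, and call $x\in U$ {\it bad} if
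\[P(\mathcal C_x)\geq\varepsilon\quad\mbox{ and }\quad\Var h(x)\leq B.\]
By Theorem \ref{main}, the first assertion follows if there are only $o(n^2)$ bad vertices.

Suppose instead that, along a subsequence, a fraction at least $\beta>0$ of the vertices is bad. Choose $x$ uniformly in $U$, and let $\nu$ be a subsequential limit of the law of the increments of $h(x+\cdot)$. For each $R$, the probability that $x+\Lambda_R\subset U$ tends to 1. So $\nu$ is a translation invariant gradient Gibbs measure. If $x$ is bad and $x+\Lambda_R\subset U$, then (\ref{total}) and Markov's inequality give
\[P\big(\mathcal C_x,\ v_R(h(x+\cdot))\leq2B/\varepsilon\big)\geq\varepsilon/2.\]
This event is local, and therefore
\begin{equation}\label{contra}
\nu\big(\mathcal C_0,\ v_R\leq2B/\varepsilon\big)\geq\beta\varepsilon/2\quad\mbox{ for every }R.
\end{equation}

Almost every ergodic component of $\nu$ is a gradient Gibbs measure, with a slope in $[-1,0]^2$. If the slope is on the boundary, the increments in one coordinate direction are almost surely constant. Then $\mathcal C_0$ has probability zero, because a square of type $c$ has unequal increments on each pair of opposite sides. If the slope is in the interior, the component is extremal and rough by (S), and $v_R\to\infty$ in probability by Lemma \ref{rough}. By dominated convergence the left side of (\ref{contra}) tends to zero, a contradiction. This argument applies equally to any other boundary conditions on the square.

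Finally, there are $(3\sqrt3/4)^{n^2+o(n^2)}$ alternating sign matrices \cite{Ze}, and each is determined by the positions of its non-zero entries. For small enough $\varepsilon$, the number of sets of at most $4\varepsilon n^2$ positions is exponentially smaller than this. So for large $n$ the expected number of non-zero entries is at least $2\varepsilon n^2$. Positions with $P(A_{ij}\neq0)<\varepsilon$ contribute at most $\varepsilon n^2$ to this expectation, so there are at least $\varepsilon n^2$ other positions. This completes the proof of Theorem \ref{asm}.

\smallskip
3. {\it Flat boundary conditions.} Take the six-vertex model in $\Lambda_n$, with $H\in\{0,1\}$ outside. For $a=b=1$ and $1\leq c\leq2$, the variance of $h(0)$ has order $\log n$ \cite{DKMO,GL}. Theorem \ref{main} then gives
\[d(h(0))=O\big((\log n)^{-\frac12}\big),\]
and this order is exact. In the full range $\max(a,b)\leq c\leq a+b$ the variance diverges \cite{GL}, so $h(0)$ is asymptotically normal there too. The displayed rate also holds for a uniformly chosen integer-valued 1-Lipschitz function on a ball of radius $n$ in the triangular lattice, with zero boundary values, whose variance at the center has order $\log n$ by \cite{GM}.

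\smallskip
4. {\it Lozenge tilings of general regions.} The height function of a uniform lozenge tiling of a simply connected region is a surface on the triangular lattice, with $m=1$ and $\ell=3$. Suppose the regions and their boundary heights converge after scaling, the limiting region having a piecewise smooth simple boundary. Let $x_n$ converge, after scaling, to an interior point at which the gradient of the limit shape is not extremal. Aggarwal \cite{Ag} proved that the tiling near $x_n$ converges to the ergodic gradient Gibbs measure $\nu$ of that slope. This measure is extremal and rough \cite{Sh,KOS}. By (\ref{total}),
\[\liminf_{n\to\infty}\Var h(x_n)\geq\E^\nu v_R\quad\mbox{ for every }R,\]
and the right side is unbounded by Lemma \ref{rough}. Hence the height is asymptotically normal at every point of the liquid region.

\end{document}
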